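\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\g}{\mathfrak g}
\newcommand{\ee}{\mathbf e}
\newcommand{\nn}{\mathbf n}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Resonant Tori and First Integrals of the Planetary Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine Poincar\'e's secular set in the planar and spatial circular
restricted three-body problem. On every resonant Kepler torus that avoids the
planet, the perturbing function has infinitely many nonzero resonant
coefficients, unless the orbits are circles in the plane of the planet. Apart
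from this exception, all these tori are destroyed. For the unrestricted problem
we prove that, in every resonance, the coefficients have the largest rank that
the symmetries allow. We deduce Poincar\'e's theorem on the absence of new first
integrals for any number of planets, over any open set of disjoint ellipses, and
in the class $C^1$.

Key Words: Three-body problem, Perturbing function, Secular set, First integrals.

AMS Mathematics Subject Classification: 70F07, 70F15, 37J30.
\end{abstract}

\section{Introduction}

Let $x_1(t)$ and $x_2(t)$ be elliptic solutions of the equation
\[
\ddot x=-x/|x|^3,\qquad x\in\R^\nu,\quad \nu=2\text{ or }3, \tag{1}
\]
with periods $T_1=pT_0$ and $T_2=qT_0$, where $p,q$ are coprime positive
integers. Put $T=pqT_0$. The first order effect of the mutual attraction of the
two bodies is described by
\[
W(\tau)=\frac1T\int_0^T\Big(\frac1{|x_1(t+\tau)-x_2(t)|}
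-\dot x_1(t+\tau)\cdot\dot x_2(t)\Big)dt. \tag{2}
\]
The integrand is the perturbing function of the three-body problem. The function
$W$ has period $T_0$. If the two ellipses are disjoint, it is real analytic and
\[
W(\tau)=\sum_{m\in\Z}B_me^{2\pi im\tau/T_0}. \tag{3}
\]
Up to a phase factor, $B_m$ is the coefficient of $e^{im(p\ell_1-q\ell_2)}$ in the
expansion of the perturbing function in the mean anomalies $\ell_1,\ell_2$.

Poincar\'e's work on non-integrability [10, Chapters V and VI] rests on two
properties of these coefficients (see also [1, 2, 7]). In the restricted problem,
where $x_2$ is circular, the resonant tori with non-constant $W$ form the
\emph{secular set}, and this set has to be dense. In the unrestricted problem,
sufficiently many of the $B_m$ have to be independent functions of the two
orbits. Poincar\'e approached both properties through the complex singular points
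of the perturbing function, which he discussed in detail for special
configurations.

Density leaves open the question of which tori belong to the secular set.
Expansions in the eccentricity, as in [12], can show that a coefficient does not
vanish identically. They do not exclude exceptional tori on which all the $B_m$
with $m\ne0$ vanish. Single coefficients do have zeros: Falcolini and Zaccaria [4]
recently studied these zeros, and common zeros of several coefficients,
numerically in the planar problem. Yagasaki [13] obtained a variant of
Poincar\'e's theorem for the restricted problem by differential Galois theory. It
concerns complete systems of integrals that are meromorphic in a complex domain.
The theorems of [9, 11] on the unrestricted problem also concern meromorphic
integrals, and the real result of [6] concerns nearly parabolic motions. These
works do not decide whether a given real resonant torus survives, or whether a
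smooth integral can exist over a small open set of ellipses.

In this paper we prove that the secular set of the circular restricted problem
contains every resonant torus that avoids the planet, except those of circular
orbits in the plane of the planet (Theorem 3). There is no restriction on the
resonance, the eccentricity or the inclination. For the unrestricted problem we
prove that in every resonance exactly $2\nu$ of the functions
$\operatorname{Re}B_m$, $\im B_m$, $m\neq0$, are independent at almost every pair of
disjoint orbits (Theorem 1). This gives the absence of new integrals for any
number of planets, assuming only $C^1$ convergence along a sequence of masses
tending to zero (Theorem 2). For three bodies and analytic integrals the last
statement is Poincar\'e's; we know of no earlier proof in the present generality.

The averaging argument in Theorem 2 and the idea of reading independence from
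singularities are due to Poincar\'e. We use real singularities, produced by
collisions, in place of his complex ones. Singularities at orbit crossings were
analysed for other purposes in [5, 8]. The plan of the proof of Theorem 3, to
continue an integral to infinity and show that it tends to zero, comes from the
work of Duistermaat and van der Kallen [3] on Laurent polynomials. Their theorem
does not apply here, because Kepler's equation is transcendental.

There are five sections. Section 2 fixes the notation, and Section 3 describes $W$
near a collision. Section 4 treats the unrestricted problem. The main result, on
the secular set, is proved in Section 5, which does not depend on Sections 3 and 4.

\section{Preliminary Facts}

We use the standard formulas of Keplerian motion [1]. By an elliptic motion we
mean a solution of (1) with negative energy $-1/(2a)$ and nonzero angular
momentum. Orient its plane and let $J$ be the rotation through $\pi/2$ in that
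plane. Write $x=r\nn$ with $|\nn|=1$, and let $\theta$ be the polar angle, $c$ the
angular momentum and $\ee$ the eccentricity vector. Then
\[
\frac{c^2}r=1+\ee\cdot\nn,\qquad \dot x=\frac1cJ(\nn+\ee),\qquad
r^2\dot\theta=c,\qquad c^2=a(1-|\ee|^2). \tag{4}
\]
The period is $2\pi a^{3/2}$, and the mean value of $|\dot x|^2$ is $1/a$. The
coordinates of $x$ are trigonometric polynomials of degree at most one in the
eccentric anomaly $E$. With $\varepsilon=|\ee|$ and time counted from the
pericentre,
\[
r=a(1-\varepsilon\cos E),\qquad t=a^{3/2}(E-\varepsilon\sin E). \tag{5}
\]

Fix $a_1,a_2$ with $(a_1/a_2)^{3/2}=p/q$. Let $\M$ be the analytic manifold of pairs
$P=(x_1,x_2)$ of elliptic motions with these semi-major axes. Its dimension is
$4\nu-2$. Let $\M^\circ$ be the open set of pairs with disjoint ellipses, and
$\mathcal C$ the closed set of pairs with $x_1(t)=x_2(t)$ for some $t$. Put
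$S_\tau P=(x_1(\cdot+\tau),x_2)$. We write $W(\tau,P)$ for the function (2). It is
analytic where $S_\tau P\notin\mathcal C$.

The group $G=SO(\nu)\times\R$ acts on $\M$ by common rotations and common time
shifts, and it preserves $W(\tau,\cdot)$. Let $\g(P)$ be the tangent space to the
orbit of $P$. An infinitesimal rotation that preserves a non-circular ellipse is
zero. Hence the action of $G$ on a single non-circular motion is locally free, and
$\g(P)$ has codimension $2\nu$ in $T_P\M$ whenever $\ee_1\ne0$.

\begin{definition}
For $X\in T_P\M$ let $XW(\tau)$ be the derivative of $W(\tau,\cdot)$ along $X$. For
$P\notin\mathcal C$ let $N(P)$ be the space of all $X$ such that $XW(\tau)$ is
constant near $\tau=0$.
\end{definition}

By analyticity, $XW(\tau)$ is then constant on the largest interval containing $0$
on which $S_\tau P\notin\mathcal C$. In particular $N(P)=\bigcap_{m\ne0}\ker dB_m$
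for $P\in\M^\circ$. We always have $\g(P)\subset N(P)$.

\begin{remark}
Suppose that $N(P)=\g(P)$ at one point of a component $\Omega$ of
$\M\setminus\mathcal C$. Then $2\nu$ of the analytic forms
$d\,\partial_\tau^kW(0,\cdot)$, $k\ge1$, are independent at that point. Their
exterior product vanishes only on a proper analytic subset of $\Omega$. Off this
subset and the set $\ee_1=0$ we have $N(P)=\g(P)$.
\end{remark}

\section{Some General Results on Collisions}

\begin{lemma}
Suppose that for the pair $P_0$ the equation $x_1(t+\tau_0)=x_2(t)$ has exactly one
solution $t_0$ modulo $T$, and that the two velocities are different there. For
$(\tau,P)$ near $(\tau_0,P_0)$ let $D$ be the minimum of $|x_1(t+\tau)-x_2(t)|^2$
over $t$ near $t_0$. Then
\[
W=-A\log D+A_0\qquad(D>0), \tag{6}
\]
where $A,A_0,D$ are analytic near $(\tau_0,P_0)$. Where $D=0$ we have $A=1/(TU)$,
with $U$ the relative speed at the collision.
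\end{lemma}

\begin{proof}
The squared distance has a nondegenerate minimum in $t$. So it equals $D+s^2$, where
$s$ is a local coordinate in $t$, and both $D$ and $s$ depend analytically on
$(\tau,P)$. Write $dt=\sum_j\gamma_js^j\,ds$. Then $\gamma_0=1/U$ where $D=0$. For
small $\eta>0$ we have $|\gamma_j|\le C(2\eta)^{-j}$ in a complex neighbourhood of
$(\tau_0,P_0)$. Up to an analytic function, $TW$ equals $\sum_j\gamma_{2j}I_j$, where
\[
I_j=\int_{-\eta}^{\eta}\frac{s^{2j}\,ds}{\sqrt{D+s^2}},\qquad
I_0=2\log\big(\eta+\sqrt{\eta^2+D}\big)-\log D .
\]
Differentiation of $s^{2j-1}\sqrt{D+s^2}$ gives
$2jI_j=2\eta^{2j-1}\sqrt{\eta^2+D}-(2j-1)DI_{j-1}$. By induction,
$I_j=-\alpha_jD^j\log D+\beta_j(D)$. Here $\alpha_0=1$, $|\alpha_j|\le1$, and
$\beta_j$ is holomorphic with $|\beta_j|\le C\eta^{2j}$ for $|D|\le\eta^2/2$. The
series for $A$ and $A_0$ therefore converge uniformly.
\end{proof}

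Call a common point of two ellipses \emph{transversal} if the velocities there are
linearly independent and, when $\nu=3$, the planes of the ellipses are distinct.
With such a point we associate a ray from the origin for every nearby pair $P$. If
$\nu=2$, it passes through the nearby common point. If $\nu=3$, it lies on the
intersection of the two planes. Let the $j$th body cross this ray at distance $r_j$,
at time $t_j$, with velocity $v_j$. The functions
\[
\delta=r_1-r_2,\qquad \sigma=t_1-t_2,\qquad U=|v_1-v_2| \tag{7}
\]
are analytic in $P$. We have $\delta\equiv0$ if $\nu=2$, and $d\delta\ne0$ if $\nu=3$,
by (4). The pair $S_\tau P$ has a collision on the ray exactly when $\delta=0$ and
$\tau\in\sigma+T_0\Z$. The time of this collision is unique modulo $T$.

\begin{definition}
A pair $P_0\notin\mathcal C$ is simple if its ellipses have exactly two common
points, both transversal, and the corresponding functions
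$\delta_\pm,\sigma_\pm,U_\pm$ satisfy $\sigma_+-\sigma_-\notin T_0\Z$ at $P_0$.
\end{definition}

\begin{lemma}
Let $P_0$ be simple and $X\in T_{P_0}\M$. Assume one of the following.

(a) $\nu=2$ and $X\in N(P_0)$.

(b) $\nu=3$ and $X=\lim X_l$, where $X_l\in N(P_l)$, $P_l\in\M^\circ$ and $P_l\to P_0$.

\noindent Then $X\delta_\pm=X\sigma_\pm=XU_\pm=0$.
\end{lemma}

\begin{proof}
Take either of the two points and omit the sign. Lemma 1 applies at
$\tau_0=\sigma(P_0)$. Put $w=\tau-\sigma$ if $\nu=2$, and $w=(\delta,\tau-\sigma)$ if
$\nu=3$. If $\nn$ is the direction of the ray, then
\[
x_1(t_2+s+\tau)-x_2(t_2+s)=\delta\nn+(\tau-\sigma)v_1+s(v_1-v_2)+O(s^2+|w|^2).
\]
By transversality, the squared length of this vector is comparable to $s^2+|w|^2$.
Hence $D$ is comparable to $|w|^2$. The components of $w$ are part of a coordinate
system in the space of $(\tau,P)$. So Taylor's formula gives $D=\langle Mw,w\rangle$
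with a smooth positive definite symmetric matrix $M$. By (6), for bounded tangent
vectors $Y$ to $\M$,
\[
YW(\tau)=-2A\,\frac{\langle Mw,Yw\rangle}{\langle Mw,w\rangle}-(YA)\log D+O(1). \tag{8}
\]
Note that $Yw$ does not depend on $\tau$.

In case (a) the points of $\sigma_++T_0\Z$ and $\sigma_-+T_0\Z$ alternate. Since $W$
has period $T_0$, the function $XW(\tau)$ is constant on one side of $\sigma$.
Multiplying (8) by $w$ and letting $w\to0$, we get $Xw=0$.

In case (b) we have $X_lW(\tau)=X_lW(0)$ for all $\tau$. These numbers converge to
$XW(0)$, because $P_0\notin\mathcal C$. Apply (8) at $P_l$ with $Y=X_l$ and
$\tau=\sigma+k\delta$, where $k=0$ or $1$. Then $w=\delta\,(1,k)$ and $\delta\ne0$.
Multiplying by $\delta$ and letting $l\to\infty$, we get
$\langle M(1,k),Xw\rangle=0$ for both values of $k$. So again $Xw=0$. Moreover, by
continuity, $XW(\tau)=XW(0)$ whenever $S_\tau P_0\notin\mathcal C$.

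In both cases $X\delta=X\sigma=0$, and (8) at $P_0$ now shows that $(XA)\log D$ stays
bounded as $\tau$ tends to $\sigma$ from one side. Thus $XA=0$ at $\tau=\sigma$. The
vector $X$ is tangent to the manifold $\delta=0$, on which
$A(\sigma(P),P)=1/(TU(P))$. Since $X\sigma=0$, it follows that $XU=0$.
\end{proof}

\section{On the First Integrals of the Planetary Problem}

\begin{theorem}
For every resonance $p:q$ and for $\nu=2,3$, the equality
\[
\bigcap_{m\ne0}\ker dB_m=\g(P)
\]
holds at all $P\in\M^\circ$ outside a closed nowhere dense set of measure zero.
\end{theorem}

\begin{proof}
\emph{The case $\nu=3$.} The manifold $\M$ is connected and has dimension $10$. The
pairs with $x_1(0)=x_2(0)$ form a manifold of dimension $7$, and $\mathcal C$ consists
of their time shifts. So $\mathcal C$ is a smooth image of a manifold of dimension
$8$, and $\M\setminus\mathcal C$ is connected. By Remark 1 it suffices to find one
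point where $N(P)=\g(P)$.

Consider pairs in distinct planes, each oriented by the motion, so that $c_j>0$. Let
$\nn$ be a unit vector lying in both planes, and $\nn_j=J_j\nn$. Let $I\in(0,\pi)$ be
the angle between $\nn_1$ and $\nn_2$. Write $\ee_j=k_j\nn+h_j\nn_j$. By (4), on the
rays with directions $\pm\nn$,
\[
\frac1{r_j}=\frac{1\pm k_j}{c_j^2},\qquad
v_j=\frac{(k_j\pm1)\nn_j-h_j\nn}{c_j},\qquad h_j^2=1-k_j^2-\frac{c_j^2}{a_j}.
\]
Where $h_1h_2\ne0$, the functions $k_1,k_2,c_1,c_2,I,\sigma_+$ are local coordinates
on the space of orbits of $G$. The equations $\delta_+=\delta_-=0$ are independent and
define the submanifold $c_1=c_2=c$, $k_1=k_2=k$. On it
\[
c^2U_\pm^2=(h_1-h_2)^2+2(1\pm k)^2(1-\cos I),\qquad
U_+^2-U_-^2=\frac{8k(1-\cos I)}{c^2}. \tag{9}
\]
The function $\Theta=\sigma_--\sigma_+$ is the time of flight of the first body from
$\nn$ to $-\nn$ minus that of the second body. It depends only on $k$ and $c$.

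Take $k=0$ and $h_1>0>h_2$. The first body has $r\le c^2$ on its way from $\nn$ to
$-\nn$, and the second has $r\le c^2$ on its way back. By (4),
$0<\Theta+T_2\le2\pi c^3$. So $\Theta$ is a non-constant analytic function of $c$ for
small $c>0$. Choose $c$ with $\partial_c\Theta\ne0$ and $\Theta\notin T_0\Z$. Choose
any $I$, and choose $\sigma_+$ with $\sigma_\pm\notin T_0\Z$. This gives a simple pair
$P_0$.

Let $X\in T_{P_0}\M$ annihilate $\delta_\pm,\sigma_\pm,U_\pm$. Then $X$ is tangent to
the submanifold. The second formula in (9) gives $Xk=0$. Next, $X\Theta=0$ gives
$Xc=0$, and the first formula in (9) gives $XI=0$. Since also $X\sigma_+=0$, we obtain
$X\in\g(P_0)$.

Now take $P_l\to P_0$ with $\delta_\pm(P_l)\ne0$, so that $P_l\in\M^\circ$. Suppose
that $N(P_l)\ne\g(P_l)$ for all $l$. Choose unit vectors $X_l\in N(P_l)$ orthogonal to
$\g(P_l)$ in some Riemannian metric. A limit point of them is a unit vector orthogonal
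to $\g(P_0)$. By Lemma 2(b) it lies in $\g(P_0)$, a contradiction.

\emph{The case $\nu=2$.} Put $\lambda_j=c_j^{-2}$. By (4) the ellipses are disjoint
exactly when $|\lambda_1\ee_1-\lambda_2\ee_2|<|\lambda_1-\lambda_2|$. Also
\[
|\lambda_1\ee_1-\lambda_2\ee_2|^2-(\lambda_1-\lambda_2)^2
=\frac{\lambda_1\lambda_2}{a_1a_2}\big(|a_1\ee_1-a_2\ee_2|^2-(a_1-a_2)^2\big).
\]
Thus $\M^\circ$ is given by $|a_1\ee_1-a_2\ee_2|<|a_1-a_2|$, and we may assume
$a_1\ne a_2$. Fix the signs of $c_1$ and $c_2$. The condition is convex in
$(\ee_1,\ee_2)$, so the corresponding part of $\M^\circ$ is connected. Its closure
contains all pairs of tangent ellipses with these signs, as one sees by shrinking both
eccentricity vectors. Let $\Omega$ be the component of $\M\setminus\mathcal C$ that
contains this part. We look for a point of $\Omega$ where $N(P)=\g(P)$.

Consider the ellipses
\[
\frac1{r_j(\theta)}=\lambda_j+\frac{\rho-\lambda_j}{\cos\phi}\cos\theta+g\sin\theta,
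\qquad
\lambda_j^2-\frac{(\rho-\lambda_j)^2}{\cos^2\phi}-g^2=\frac{\lambda_j}{a_j}. \tag{10}
\]
The second equation says that the semi-major axis is $a_j$. For $\phi=0$ it reads
$\lambda_j(2\rho-1/a_j)=\rho^2+g^2$. Fix $\rho_0>\max_j1/(2a_j)$. Near
$(\rho,g,\phi)=(\rho_0,0,0)$ the equation defines analytic functions
$\lambda_1\ne\lambda_2$, and
\[
1/r_1-1/r_2=(\lambda_1-\lambda_2)(1-\cos\theta/\cos\phi).
\]
So the ellipses are tangent for $\phi=0$. For small $\phi>0$ they cross transversally
at $\theta=\pm\phi$, where $1/r=\rho\pm g\sin\phi$. Every pair near such a crossing pair
has the form (10), with $\theta$ measured from the bisector of the two rays. Hence
$\rho,g,\phi,\sigma_+$ are local coordinates on the space of orbits of $G$.

By (4), at a common point,
\[
U^2=-\frac{2(c_1-c_2)^2}{c_1c_2\,r}+\frac{2(1-\ee_1\cdot\ee_2)}{c_1c_2}
-\frac1{a_1}-\frac1{a_2}.
\]
Therefore
\[
U_+^2-U_-^2=-\frac{4(c_1-c_2)^2}{c_1c_2}\,g\sin\phi,\qquad
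\Theta:=\sigma_+-\sigma_-=\int_{-\phi}^{\phi}
\Big(\frac{r_1^2}{c_1}-\frac{r_2^2}{c_2}\Big)d\theta. \tag{11}
\]
At $g=\phi=0$ we have $\partial_\rho\Theta=0$ and
$\partial_\phi\Theta=2\rho^{-2}(1/c_1-1/c_2)\ne0$. There also
\[
U_+=\big|\sqrt{2\rho-1/a_1}\pm\sqrt{2\rho-1/a_2}\,\big|,
\]
with the sign determined by that of $c_1c_2$, and so $\partial_\rho U_+\ne0$. Thus the
Jacobian of $(\Theta,U_+)$ with respect to $(\rho,\phi)$ is nonzero for $g=0$ and small
$\phi$.

Take $\rho=\rho_0$, $g=0$ and $\sigma_+=T_0/2$. For small $\phi\ge0$ these pairs form a
curve in $\M\setminus\mathcal C$ that starts at a tangent pair. The curve therefore lies
in $\Omega$. Its point $P_0$ with small $\phi>0$ is simple. If $X\in N(P_0)$, then
Lemma 2(a) and the first formula in (11) give $Xg=0$. The Jacobian then gives
$X\rho=X\phi=0$. Since $X\sigma_+=0$, we get $X\in\g(P_0)$. Remark 1 completes the proof.
\end{proof}

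Now consider a sun of mass $1$ and $n\ge2$ planets of masses $\mu m_1,\dots,\mu m_n$,
with fixed $m_j>0$. In canonical heliocentric coordinates, with the momenta and the
energy divided by $\mu$, the Hamiltonian is $H_\mu=H_0+\mu F$, where
\[
H_0=\sum_j\Big(\frac{|y_j|^2}{2m_j}-\frac{m_j}{|x_j|}\Big),\qquad
F=\frac12\Big|\sum_jy_j\Big|^2-\sum_{i<j}\frac{m_im_j}{|x_i-x_j|}.
\]
The angular momentum $L=\sum_jx_j\wedge y_j$ is a first integral. We write $dL$ for the
exterior product of the differentials of its one or three components.

Let $S^j_\tau$ be the flow of the $j$th summand of $H_0$. It moves the $j$th planet
according to (1), with $\dot x_j=y_j/m_j$. Let $\mathcal U$ be an open set, invariant
under all the $S^j_\tau$, on which these $n$ motions are elliptic with pairwise disjoint
ellipses. Thus $\mathcal U$ is a union of $n$-dimensional tori, one for each point of an
arbitrary open set of configurations of disjoint ellipses.

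\begin{theorem}
Let $0\ne\mu_l\to0$, and let $\Phi_l\in C^1(\mathcal U)$ satisfy
$\mu_l^{-1}\{\Phi_l,H_{\mu_l}\}\to0$ uniformly on compact sets. (For example, $\Phi_l$
may be a first integral of $H_{\mu_l}$.) If $\Phi_l\to\Phi$ in $C^1$ on compact sets,
then
\[
d\Phi\wedge dH_0\wedge dL=0\quad\text{on }\mathcal U. \tag{12}
\]
\end{theorem}

\begin{proof}
In the limit $\{\Phi,H_0\}=0$. So $\Phi$ is constant on the tori with rationally
independent frequencies $a_j^{-3/2}$, and by continuity on all the tori. Its Hamiltonian
vector field $X$ is therefore invariant under every $S^j_\tau$, and $Xa_j=0$ for all $j$.

Let $Q\in\mathcal U$ be a point at which the $n$ motions have a common period $T'$. The
integral of $\{\Phi_l,H_0\}$ over the closed $H_0$-orbit of $Q$ is zero. Hence the
integral of $\{\Phi_l,F\}$ tends to zero, and the integral of $XF$ vanishes. Since $X$ is
invariant, this says that $X$ annihilates at $Q$ the average of $F$ along the flow over
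the time $T'$. On the manifold where the $a_j$ keep their values at $Q$, this average is
\[
\sum_j\frac{m_j^2}{2a_j}-\sum_{i<j}m_im_jW(0,P_{ij}).
\]
Here $P_{ij}$ is the pair formed by the $i$th and $j$th motions. Let $X_{ij}$ be the
corresponding projection of $X(Q)$. Applying the same argument at
$S^1_{\tau_1}\cdots S^n_{\tau_n}Q$, we get
\[
\sum_{i<j}m_im_j\,X_{ij}W(\tau_i-\tau_j)=0\qquad\text{for all }\tau_1,\dots,\tau_n.
\]
Differentiation in $\tau_i$ and $\tau_j$ shows that the periodic function $X_{ij}W$ has
zero second derivative. Thus $X_{ij}\in N(P_{ij})$.

By Theorem 1, the points $Q$ of this kind with $\ee_1\ne0$ and $N(P_{1j})=\g(P_{1j})$ for
$j=2,\dots,n$ are dense in $\mathcal U$. At such a point each $X_{1j}$ is generated by an
element of the Lie algebra of $G$. That element is determined by its action on the first
motion, so it is the same for all $j$. Hence $X(Q)$ is the sum of a common rotation and a
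common time shift. Equivalently, $d\Phi(Q)$ is a linear combination of $dH_0$ and the
differentials of the components of $L$. Continuity gives (12).
\end{proof}

\begin{corollary}
Let $\Phi_\mu$ be a first integral of $H_\mu$ on $\mathcal U$ for $|\mu|<\mu_0$, and put
$\omega_\mu=d\Phi_\mu\wedge dH_\mu\wedge dL$.

(a) If the $\Phi_\mu$ are bounded in $C^2$ on compact sets, then $\omega_\mu\to0$ as
$\mu\to0$, uniformly on compact sets.

(b) If $\Phi_\mu(Q)$ is $C^\infty$ in $(Q,\mu)$, then $\omega_\mu$ vanishes to infinite
order at $\mu=0$. If it is real analytic, then $\omega_\mu\equiv0$.
\end{corollary}

\begin{proof}
Part (a) follows from Theorem 2 and the Arzel\`a--Ascoli theorem. For (b), take a torus
with $\ee_1\ne0$. Near it, $H_0$ and the components of $L$ are part of a coordinate
system on the space of tori. By Theorem 2, $\Phi_0=f(H_0,L)$ over a coordinate box, with
$f$ smooth. Over a smaller box and for small $\mu$,
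\[
\Phi^{(1)}_\mu=\mu^{-1}\big(\Phi_\mu-f(H_\mu,L)\big)
\]
is again a smooth family of first integrals. Repeating this $k$ times, we obtain
$\omega_\mu=\mu^k\,d\Phi^{(k)}_\mu\wedge dH_\mu\wedge dL$. Such tori are dense, and (b)
follows.
\end{proof}

\section{The Secular Set of the Restricted Problem}

In this section $x_2(t)=(\cos t,\sin t,0)$, and $x_1$ is an elliptic motion in $\R^3$ with
semi-major axis $a=(p/q)^{2/3}$. Thus $T=2\pi p$ and $T_0=2\pi/q$. The planar problem is
included as a special case.

\begin{theorem}[Main Result]
Suppose that the orbit of $x_1$ does not meet the orbit of $x_2$.

(a) If the orbit of $x_1$ is a circle in the plane of $x_2$, then $W$ is constant.

(b) In every other case $\limsup_{m\to\infty}|B_m|^{1/m}>0$. In particular, $W$ is not
constant and infinitely many $B_m$ are nonzero.
\end{theorem}

In case (a) the integrand in (2) depends only on the difference of the polar angles. This
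difference changes at a constant nonzero rate, which proves (a).

The second term in (2) contributes a linear combination of $\cos\tau$ and $\sin\tau$. So
(b) says that
\[
V(\tau)=\frac1T\int_0^T\frac{dt}{|x_1(t)-x_2(t-\tau)|}
\]
does not extend to an entire function. A time shift of $x_1$, or a rotation of $x_1$ about
the third axis, only translates $V$.

Suppose first that the orbit is a circle of inclination $I\in(0,\pi)$. Then $a\ne1$, and we
may take $x_1=a(\cos E,\cos I\sin E,\sin I\sin E)$ with $E=qt/p$. With $\theta=t-\tau$,
\[
|x_1-x_2|^2=1+a^2-a(1+\cos I)\cos(E-\theta)-a(1-\cos I)\cos(E+\theta).
\]
Since $2a<1+a^2$, the binomial series for the power $-1/2$ converges absolutely. All its
coefficients in $e^{\pm i(E-\theta)}$ and $e^{\pm i(E+\theta)}$ are positive. The monomial
\[
e^{im(p+q)(E-\theta)}e^{im(p-q)(E+\theta)}=e^{2imq\tau}
\]
alone gives $B_{2m}\ge\gamma^m$ for some $\gamma>0$ and all $m\ge1$. This proves (b) for
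circles.

From now on $0<\varepsilon<1$, and $t=t(E)$ is given by (5). Primes denote derivatives in
$E$. Let $z$ and $\tilde z$ be the trigonometric polynomials $x_1^{(1)}\pm ix_1^{(2)}$,
formed from the first two coordinates of $x_1$. They are not identically zero. Put
\[
\varrho=1+r^2,\qquad u=e^{i(t(E)-\tau)},\qquad \Delta(E,\tau)=\varrho-z/u-\tilde zu .
\]
These are holomorphic functions of $\tau\in\mathbb C$ and $E\in\Sigma=\mathbb C/2\pi q\Z$.
The form $dt$ and the function $\im t$ are single-valued on $\Sigma$. For real $\tau$,
\[
V(\tau)=\frac1T\int_\Gamma\frac{dt}{\sqrt{\Delta(E,\tau)}}, \tag{13}
\]
where $\Gamma$ is the real circle in $\Sigma$.

We need a factorization of $\Delta$. The function $\tilde z$ has finitely many zeros on
$\Sigma$, each of order at most two. By (1) and (5) it solves the linear equation
$ry''-r'y'+ay=0$. So at a double zero $r=0$ and $\varrho=1$.

Let $\mathcal E$ be the union of the two \emph{ends} $|\im E|\ge\Lambda$, with $\Lambda$
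large, and of small closed discs around the double zeros of $\tilde z$. We write
$\lesssim$ and $\asymp$ for estimates with constants that depend only on $x_1$ and these
choices. In the ends,
\[
|t'|\asymp e^{|\im E|},\quad |\varrho|\asymp|t'|^2,\quad
|t'|^{-1}\lesssim|z|,|\tilde z|\lesssim|t'|,\quad |t''|+|\im t|\lesssim|t'|. \tag{14}
\]
We may therefore assume that $|z\tilde z/\varrho^2|\le10^{-3}$ on $\mathcal E$. Define there
\[
b=\frac\varrho2\Big(1+\sqrt{1-4z\tilde z/\varrho^2}\Big),\qquad
\kappa_1=\frac{\tilde zu}b,\qquad \kappa_2=\frac z{bu}.
\]
Since $b+z\tilde z/b=\varrho$, we have
\[
\Delta=b(1-\kappa_1)(1-\kappa_2),\qquad |b|\asymp|\varrho|,\qquad
|\kappa_1\kappa_2|\le10^{-2}. \tag{15}
\]
The function $\kappa_j$ is constant along solutions of $dE/d\tau=\xi_j(E)$, where
\[
\xi_1=\big(t'-i(\log(\tilde z/b))'\big)^{-1},\qquad
\xi_2=\big(t'+i(\log(z/b))'\big)^{-1}.
\]
In each end, $\tilde z/b$ and $z/b$ are meromorphic functions of $e^{\pm iE}$ near $0$. So
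for large $\Lambda$ their logarithmic derivatives in $E$ are bounded, together with the
derivatives of the latter. Thus in the ends the $\xi_j$ are bounded and nonzero, and
\[
t'\xi_j=1+O(|t'|^{-1}),\qquad \frac d{dt}(t'\xi_j)=O(|t'|^{-2}). \tag{16}
\]
In a disc around a double zero $E_0$ we use only $\xi_1$. There
$i\xi_1=-\frac12(E-E_0)+O((E-E_0)^2)$. We take the disc so small that $\xi_1$ is holomorphic
on it and
\[
\operatorname{Re}(i\xi_1')\le-1/3. \tag{17}
\]

Assume now that $V$ is entire. Consider a piecewise smooth closed curve $\Gamma\subset\Sigma$
on which $\Delta(\cdot,\tau_0)\ne0$, together with a continuous branch of $\sqrt\Delta$ on it.
We say that $\Gamma$ \emph{represents $V$ at $\tau_0$} if (13) holds for $\tau$ near $\tau_0$.
By Cauchy's theorem and the identity theorem, this property is preserved by any continuous
deformation of $(\Gamma,\tau_0)$ that avoids the set $\mathcal Z=\{\Delta=0\}$.

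\begin{lemma}
There is a closed discrete set $\mathcal S\subset\mathbb C$ such that $V$ is represented by
some curve at every $\tau_0\notin\mathcal S$.
\end{lemma}

\begin{proof}
In the ends, $\mathcal Z$ is the disjoint union of the sets $\kappa_1=1$ and $\kappa_2=1$.
Locally these are graphs $E=E(\tau)$ with bounded derivative $\xi_j$. In particular, the
analytic curve $\mathcal Z$ has no component on which $\tau$ is constant. The points at which
it is not locally the graph of a holomorphic function of $\tau$ therefore form a closed discrete
set. They lie in the compact part $|\im E|\le\Lambda$ of $\Sigma$. So their values of $\tau$ form
a closed discrete set $\mathcal S$.

Join a real point to $\tau_0$ by a smooth path that avoids $\mathcal S$. Along this path, a
partition of unity extends the velocities of the zeros of $\Delta$ to a smooth, bounded,
time-dependent vector field on $\Sigma$. Its flow exists along the whole path and carries the
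zeros to the zeros. Hence it carries the real circle to a curve representing $V$ at $\tau_0$.
\end{proof}

\begin{lemma}
$V(\tau)\to0$ as $\im\tau\to+\infty$, uniformly for $0\le\operatorname{Re}\tau\le2\pi$.
\end{lemma}

\begin{proof}
We fix a large number $M$, and then a larger number $R$ such that the line $\im\tau=R$ avoids
$\mathcal S$. Throughout the proof $\im\tau\ge R$.

\emph{Step 1. Two regions.} Surround the simple zeros of $\tilde z$ by small discs disjoint from
$\mathcal E$. Let $K$ be the closure of the complement of these discs and $\mathcal E$. It is
compact, and $\tilde z\ne0$ on $K$. On compact subsets of $\Sigma$ we have
$|u|\asymp e^{\im\tau}$. So, for large $R$, we have $|\Delta|\asymp|\tilde zu|$ on $K$ and
$|\kappa_1|>10$ on $\partial\mathcal E$. By Rouch\'e's theorem, each disc around a simple zero
contains exactly one zero of $\Delta(\cdot,\tau)$. Define the sets of points $(E,\tau)$
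\[
\mathcal A=\{E\in K\}\cup\{E\in\mathcal E,\ |\kappa_1|>2\},\qquad
\mathcal B=\{E\in\mathcal E,\ |\kappa_1|<4\}.
\]
By (15), $|\Delta|\asymp|\tilde zu|$ on all of $\mathcal A$. Replacing $\tau$ by $\tau+is$, with
$s\ge0$ and $E$ fixed, multiplies $u$ by $e^s$ and maps $\mathcal A$ into itself.

At a point of $\mathcal B$ lying in an end, (14) and (15) give
$e^{\im\tau-\im t}=|u|\lesssim|t'|^3$. Since $|\im t|\lesssim|t'|$, it follows that
\[
\im\tau\lesssim|t'|. \tag{18}
\]
The constant does not depend on $M$ or $R$.

\emph{Step 2. A flow on $\mathcal B$.} Let $\chi_0:\R\to[0,1]$ be smooth, equal to $0$ on
$(-\infty,-1]$ and to $1$ on $[1,\infty)$. Put $\chi=\chi_0(M^{-1}\log|u|)$. Consider the flow
\[
\frac{d\tau}{ds}=i,\qquad \frac{dE}{ds}=i\xi, \tag{19}
\]
where $\xi=\chi\xi_1+(1-\chi)\xi_2$ in the ends and $\xi=\xi_1$ in the discs of $\mathcal E$.

On the part of $\mathcal B$ in the ends, $|z/b|+|\tilde z/b|\lesssim1/R$ by (14) and (18). So for
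large $R$, the inequality $|\kappa_1|\ge1/4$ implies $\chi=1$, and $|\kappa_2|\ge1/4$ implies
$\chi=0$. In the discs, $\kappa_1$ is constant along (19) and $|\kappa_2|<1/4$. Thus along a
trajectory each $\kappa_j$ either is constant or stays in the disc $|\kappa_j|\le1/4$. Since $\xi$
is bounded and $|\kappa_1|>10$ on $\partial\mathcal E$, trajectories stay in $\mathcal B$ for all
$s\ge0$. On trajectories that start in a compact subset of $\mathcal B\setminus\mathcal Z$, the
ratio $|\Delta/b|$ is bounded below by a positive constant.

In the ends, use $t$ as a local coordinate. The velocity is $it'\xi$, and
$\log|u|=\im\tau-\im t$. By (16) and (18), the real differential of the velocity has norm at most
\[
C\big(M^{-1}|t'|^{-1}+|t'|^{-2}\big)\le\frac1{2\im\tau},
\]
provided $M$ and then $R$ are large enough. By Gronwall's inequality, the flow starting at
$\im\tau=R$ increases lengths in the metric $|dt|$ by a factor of at most $(1+s/R)^{1/2}$. Also
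$|b|^{1/2}\gtrsim R+s$, by (14), (15) and (18).

In the discs, (17) shows that lengths in the metric $|dE|$, and the distance to $E_0$, are
multiplied by at most $e^{-s/3}$. There $|b|\asymp1$ and $t'$ is bounded.

In both cases we obtain two estimates. If $\gamma_s$ is the image under the flow of a compact arc
in $\mathcal B\setminus\mathcal Z$ over a point with $\im\tau=R$, then
\[
\int_{\gamma_s}\frac{|dt|}{|\Delta|^{1/2}}=O(s^{-1/2})\qquad(s\to\infty). \tag{20}
\]
Along any trajectory starting at $\im\tau=R$,
\[
|b|^{-1/2}\,|dt/ds|=O\big((1+s)^{-1}\big). \tag{21}
\]

\emph{Step 3. Deformation of the curve.} Let $\im\tau_0=R$, and let $\Gamma$ represent $V$ at
$\tau_0$. A disc with one point removed retracts onto its boundary. So we may assume that
$\Gamma\subset K\cup\mathcal E$. Over $\tau_0$ the sets $\mathcal A$ and $\mathcal B$ form a
relatively open cover of $K\cup\mathcal E$. Divide $\Gamma$ into finitely many arcs that lie
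alternately in $\mathcal A$ and $\mathcal B$; possibly there is only one. At each junction
$2<|\kappa_1|<4$.

Define a curve $\Gamma_s$ over $\tau_0+is$ as follows. Keep the arcs in $\mathcal A$ fixed in
$\Sigma$. Move the arcs in $\mathcal B$ by the flow (19) for time $s$. Close the gap at each
junction $E_*$ by its trajectory $E_*(s')$, $0\le s'\le s$.

The function $\kappa_1$ is constant along the trajectory of a junction. Therefore
\[
|\kappa_1(E_*(s'),\tau_0+is)|=e^{s-s'}|\kappa_1(E_*,\tau_0)|>2e^{s-s'}.
\]
So the connecting arcs lie in $\mathcal A$, and $|\Delta|\gtrsim|b|e^{s-s'}$ on them. Thus the
continuous family $\Gamma_s$ avoids $\mathcal Z$, and $\Gamma_s$ represents $V$ at $\tau_0+is$.

We estimate the integral (13) over $\Gamma_s$. The fixed arcs contribute $O(e^{-s/2})$. The moving
arcs contribute $O(s^{-1/2})$, by (20). By (21), each connecting arc contributes at most a constant
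times
\[
\int_0^s\frac{e^{-(s-s')/2}}{1+s'}\,ds'=O(s^{-1}).
\]
Hence $V(\tau_0+is)=O(s^{-1/2})$. The same curve and the same division serve for all points of the
line $\im\tau=R$ near $\tau_0$, with uniform constants. Compactness of the segment
$0\le\operatorname{Re}\tau\le2\pi$ gives the lemma.
\end{proof}

Since $V$ is entire and $2\pi$-periodic, the integral $\int_0^{2\pi}V(\sigma+is)\,d\sigma$ does not
depend on $s$. It is positive for $s=0$, whereas by Lemma 4 it tends to zero as $s\to\infty$. This
contradiction completes the proof of Theorem 3.

\medskip
In heliocentric coordinates the circular restricted problem is
\[
\ddot x=-(1-\mu)\frac x{|x|^3}+\mu\nabla_x\Big(\frac1{|x-x_2(t)|}-x\cdot x_2(t)\Big). \tag{22}
\]
For $\mu=0$, in the frame rotating with $x_2$, the motions $x_1(\cdot+\tau)$ are the periodic orbits
that fill a resonant torus. Say that such an orbit \emph{survives} if it is a locally uniform limit
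of solutions of (22), with $0\ne\mu\to0$, that are periodic in the rotating frame with periods
tending to $kT$ for some integer $k\ge1$.

\begin{corollary}
In case (b) of Theorem 3, the orbit $x_1(\cdot+\tau)$ survives for only finitely many values of
$\tau$ modulo $T_0$. Thus no such torus persists as a torus of periodic orbits.
\end{corollary}

\begin{proof}
Along a solution that is periodic in the rotating frame, the third component of $x\wedge\dot x$ is
periodic. Its time derivative is $\mu$ times the derivative of the bracket in (22) with respect to
rotation of $x$ about the third axis. Integrate over a period, divide by $\mu$ and pass to the limit.
For the limit orbit the mean of the bracket is $W(\tau)$, since $x_2=-\ddot x_2$ and we may integrate
by parts. Rotating this orbit through an angle $\alpha$ changes the mean to $W(\tau+\alpha)$. So
$dW/d\tau=0$ at a surviving orbit. By Theorem 3, $W$ is a non-constant periodic analytic function,
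and it has finitely many critical points in a period.
\end{proof}

\begin{remark}
The proof of Theorem 3(b) does not use the relation $a^{3/2}=p/q$, once $t(E)$ is defined as
$(p/q)(E-\varepsilon\sin E)$. So for any orbit as in (b), resonant or not, and any coprime $p,q>0$,
infinitely many of the coefficients of $e^{im(p\ell_1-q\ell_2)}$ in the perturbing function are
nonzero. In particular, the zero sets of these coefficients, of the kind computed in [4], have no
common point with $\varepsilon>0$.
\end{remark}

\begin{remark}
When both orbits are eccentric, Theorem 1 shows that $W$ is non-constant outside a closed set of
measure zero in each resonance. We do not prove that it is non-constant for every such pair.
\end{remark}

\begin{thebibliography}{13}
\bibitem{1} V. I. Arnold, V. V. Kozlov, A. I. Neishtadt, \emph{Mathematical Aspects of Classical and
Celestial Mechanics}, 3rd ed., Springer, 2006.
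\bibitem{2} A. Chenciner, Poincar\'e and the three-body problem, S\'eminaire Poincar\'e XVI (2012),
45--133.
\bibitem{3} J. J. Duistermaat, W. van der Kallen, Constant terms in powers of a Laurent polynomial,
Indag. Math. 9 (1998), 221--231.
\bibitem{4} C. Falcolini, D. Zaccaria, On the analytic properties of the perturbing function in the
PCR3Body Problem, arXiv:2508.10621.
\bibitem{5} G. F. Gronchi, C. Tardioli, The evolution of the orbit distance in the double averaged
restricted 3-body problem with crossing singularities, arXiv:1206.2584.
\bibitem{6} M. Guardia, P. Mart\'in, T. M. Seara, Oscillatory motions for the restricted planar
circular three body problem, Invent. Math. 203 (2016), 417--492.
\bibitem{7} V. V. Kozlov, \emph{Symmetries, Topology and Resonances in Hamiltonian Mechanics},
Springer, 1996.
\bibitem{8} S. Mar\`o, G. F. Gronchi, Long term dynamics for the restricted $N$-body problem with
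mean motion resonances and crossing singularities, arXiv:1701.09106.
\bibitem{9} J. J. Morales-Ruiz, S. Simon, On the meromorphic non-integrability of some $N$-body
problems, Discrete Contin. Dyn. Syst. 24 (2009), 1225--1273.
\bibitem{10} H. Poincar\'e, \emph{Les M\'ethodes Nouvelles de la M\'ecanique C\'eleste}, Tome I,
Gauthier-Villars, 1892.
\bibitem{11} A. Tsygvintsev, The meromorphic non-integrability of the three-body problem, J. Reine
Angew. Math. 537 (2001), 127--149.
\bibitem{12} D. Viswanath, Stable manifolds and homoclinic points near resonances in the restricted
three-body problem, arXiv:math/0508246.
\bibitem{13} K. Yagasaki, A new proof of Poincar\'e's result on the restricted three-body problem,
arXiv:2111.11031.
\end{thebibliography}

\end{document}
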